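\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\jb}[1]{\langle #1\rangle}

\title[The March--Young and Lieb--Thirring problems]
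{The Exact Thomas--Fermi Constant with a Gradient Remainder in the March--Young and Lieb--Thirring Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\rho$ be a density on $\R^d$, and let $T[\rho]$ be the least kinetic energy of a fermionic one-particle density matrix with density $\rho$. We prove
\[
 \Bigl|T[\rho]-K_d\int\rho^{1+2/d}\Bigr|\leq C_d\int|\nabla\sqrt\rho|^2,
\]
where $K_d$ is exactly the Thomas--Fermi constant. The upper bound is the March--Young conjecture, up to the value of the coefficient of the gradient term. The lower bound is the Lieb--Thirring inequality with the conjectured constant and a gradient correction. The proof averages spectral projections of first-order operators over finitely many directions. It follows that Thomas--Fermi--von Weizs\"acker theory, with a universal coefficient, bounds the ground state energy of every molecule from above. We also lower the best known Lieb--Thirring constant in every dimension $d\geq2$.
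\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\rho\geq0$ be a function on $\R^d$ with $\sqrt\rho\in H^1(\R^d)$. Its fermionic kinetic energy is
\begin{equation}\label{eq:T}
 T[\rho]:=\inf\bigl\{\Tr(-\Delta\gamma):\ 0\leq\gamma\leq1\text{ on }L^2(\R^d),\ \rho_\gamma=\rho\bigr\},
\end{equation}
where $\rho_\gamma(x)=\gamma(x,x)$ is the density of $\gamma$. Thomas--Fermi theory replaces $T[\rho]$ by $K_d\int\rho^{1+2/d}$, with
\[
 K_d:=\frac d{d+2}\,\rho_0^{-2/d},\qquad
 \rho_0:=(2\pi)^{-d}\,|\{p\in\R^d:|p|<1\}|.
\]
Two classical conjectures say that this approximation yields inequalities with no loss in the constant:
\begin{equation}\label{eq:conj}
 K_d\int\rho^{1+2/d}\ \overset{?}{\leq}\ T[\rho]\ \overset{?}{\leq}\
 K_d\int\rho^{1+2/d}+\int|\nabla\sqrt\rho|^2 .
\end{equation}
The first, for $d\geq3$, is due to Lieb and Thirring \cite{LT}. It is false for $d=1,2$. The second goes back to March and Young \cite{MY}, whose argument is valid only for $d=1$; see Lieb \cite{Lieb83} and the discussion in \cite{LLS}.

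On the line, both sides are now understood through the cumulative-density coordinate. March and Young used it to construct their trial state. Benguria and Loss \cite{BL} used it to reduce the two-state Lieb--Thirring inequality to the Ovals problem. Suragan obtained a near-sharp bound for that problem by averaging one-dimensional inequalities over directions \cite{S1}, and later solved it \cite{S2}. Read and Schulz \cite{RS} found the sharp one-dimensional kinetic inequality for any number of states by means of a cumulative mass matrix; the other exponents are treated in \cite{OA}.

In higher dimensions the known estimates lose in the leading constant. For $0<\varepsilon<1$,
\begin{equation}\label{eq:known}
 \Bigl|T[\rho]-K_d\int\rho^{1+2/d}\Bigr|
 \leq\varepsilon\int\rho^{1+2/d}+\frac{C_d}{\varepsilon}\int|\nabla\sqrt\rho|^2 .
\end{equation}
The upper bound on $T[\rho]$ here is due to Lewin, Lieb and Seiringer \cite{LLS}. The lower bound is due to Nam \cite{Nam}, with a higher power of $1/\varepsilon$, and to Seiringer and Solovej \cite{SS}. We know of no published proof, for any $d\geq2$, that either side of \eqref{eq:conj} holds with the constant $K_d$ and some finite multiple of the gradient term. Our main result establishes both.

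\begin{theorem}\label{thm:main}
For every $d\geq1$ there is a constant $C_d$ such that, for all $\rho\geq0$ with $\sqrt\rho\in H^1(\R^d)$,
\begin{align}
 T[\rho]&\leq K_d\int_{\R^d}\rho^{1+2/d}\dd x+C_d\int_{\R^d}|\nabla\sqrt\rho|^2\dd x,\label{eq:upper}\\
 T[\rho]&\geq K_d\int_{\R^d}\rho^{1+2/d}\dd x-C_d\int_{\R^d}|\nabla\sqrt\rho|^2\dd x.\label{eq:lower}
\end{align}
\end{theorem}

For a slowly varying density $\rho(hx)$, the relative error in \eqref{eq:known} is $O(h)$. Theorem \ref{thm:main} gives $O(h^2)$, the order predicted by the formal gradient expansion, and it assumes only the regularity needed for $T[\rho]$ to be finite. The same scaling shows that $K_d$ is optimal in both inequalities.

The motivation for the March--Young problem is to show that Thomas--Fermi--von Weizs\"acker theory is a variational upper bound. Let $E_N$ be the bottom of the spectrum of
\[
 \sum_{j=1}^N\bigl(-\Delta_j-V(x_j)\bigr)+\sum_{i<j}|x_i-x_j|^{-1}
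 \qquad\text{on }\bigwedge^NL^2(\R^3;\mathbb C^2).
\]

\begin{corollary}\label{cor:TFW}
Let $V\in L^{5/2}(\R^3)+L^\infty(\R^3)$ be real. For every $N$ and every $\rho\geq0$ with $\sqrt\rho\in H^1(\R^3)$ and $\int\rho=N$,
\[
 E_N\leq\int\Bigl(2^{-2/3}K_3\,\rho^{5/3}+C_3|\nabla\sqrt\rho|^2-V\rho\Bigr)\dd x
 +\frac12\iint\frac{\rho(x)\rho(y)}{|x-y|}\dd x\dd y .
\]
\end{corollary}

Let us explain how the loss in \eqref{eq:known} is avoided. It comes from smearing the Fermi surface, so the Fermi surface has to be kept sharp. Near a direction $e$, the Fermi sphere is the zero set of a first-order operator $-i\,e\cdot\nabla-M$, where $M$ acts only in the transverse variables. An operator-valued version of the cumulative-density phase conjugates this operator to $-i\,e\cdot\nabla$. Its negative spectral projection is therefore explicit, and near the diagonal it depends on $M$ in a local and twice differentiable way. We glue $2d$ such projections with a partition of unity in momentum. The energy of the resulting state is a local functional of the density, whose first-order deviation from Thomas--Fermi theory integrates to zero. The same operators give a factorization that proves \eqref{eq:lower}. Microlocal reduction to first-order evolution operators is a classical device \cite{Hor,KTZ}, and treating the transverse variables as operator-valued is the point of view of Laptev and Weidl \cite{LW}.

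Theorem \ref{thm:main} does not settle \eqref{eq:conj} as stated. We do not compute $C_d$, and the values $C_d=1$ in \eqref{eq:upper} and $C_d=0$ in \eqref{eq:lower} are beyond our method. Without a gradient term we obtain a smaller improvement. Let $L_{1,d}$ be the optimal constant in
\[
 \Tr(-\Delta-V)_-\leq L_{1,d}\int_{\R^d}V_+^{1+d/2}\dd x .
\]
The first inequality in \eqref{eq:conj} is equivalent to $L_{1,d}=L_{1,d}^{\rm cl}:=2\rho_0/(d+2)$. The best published bound is $L_{1,d}/L^{\rm cl}_{1,d}\leq2/\sqrt3=1.1547\ldots$, and it is an equality for $d=1$ \cite{RS}.

\begin{theorem}\label{thm:constant}
For every $d\geq2$,
\[
 \frac{L_{1,d}}{L^{\rm cl}_{1,d}}\leq\frac{1+\sqrt{5/3}}2=1.1454\ldots .
\]
\end{theorem}

Section \ref{sec:regular} sets up a calculus of local functionals and shows that it contains the spectral projections of first-order operators. Sections \ref{sec:upper} and \ref{sec:lower} prove the two bounds in the region where the density is close to $\rho_0$. They are assembled into Theorem \ref{thm:main} and Corollary \ref{cor:TFW} in Section \ref{sec:glue}. Section \ref{sec:constant}, which is independent of the others, proves Theorem \ref{thm:constant}.

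\section{Regular functionals and the technical lemma}\label{sec:regular}

We write $D=-i\nabla$, $\jb z=(1+|z|^2)^{1/2}$ and $W_x=W(x+\cdot)$. Constants depend only on $d$ and on auxiliary functions that are fixed in terms of $d$. Set
\[
 \dd\mu(z):=\jb z^{-d-5}\dd z,\qquad |u|_*:=\|u\|_{L^2(\mu)} .
\]
For a small $\varepsilon_0>0$, let $I=[-\varepsilon_0,\varepsilon_0]$ and let $\B$ be the set of continuous functions $W:\R^d\to I$. One should think of $1+W$ as a local Fermi energy. We identify $t\in I$ with a constant function.

\begin{definition}
A map $F$ from $\B$ to a Fr\'echet space $X$ is \emph{regular} if there are continuous linear maps $F_t':L^2(\mu)\to X$ such that, for each continuous seminorm on $X$,
\begin{equation}\label{eq:regular}
 \bigl\|F[W]-F[t]-F'_t(W-t)\bigr\|\leq C\,|W-t|_*^2\qquad(W\in\B,\ t\in I),
\end{equation}
and if $t\mapsto F[t]$ and $t\mapsto F_t'$ are of class $C^2$, the latter in the operator seminorms.
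\end{definition}

Regular maps are bounded. Regularity is preserved by continuous multilinear operations and, for scalar maps, by composition with smooth functions.

If $W$ is periodic with a cube $\Omega$ as period cell, put
\[
 \N(W)^2:=\int_\Omega|W_x-W(x)|_*^2\dd x .
\]
On the Fourier side $\N^2$ has the weight $\int|e^{iq\cdot z}-1|^2\dd\mu(z)$, which is comparable to $\min\{1,|q|^2\}$. Hence, with norms in $L^2(\Omega)$ and constants independent of $\Omega$,
\begin{equation}\label{eq:N}
 \N(W)\leq C\min\{\|W\|,\|\nabla W\|\},\qquad
 \|W_z-W\|\leq C\jb z\,\N(W).
\end{equation}

\begin{lemma}\label{lem:integrate}
Let $F(s,W)=\Phi(s,F_1[W],\ldots,F_k[W])$, where $\Phi$ is smooth and the $F_i$ are real regular maps. Suppose that $F(t,t)=0$ for all $t\in I$. Then, for periodic $W\in\B$,
\[
 \Bigl|\int_\Omega F(W(x),W_x)\dd x\Bigr|\leq C\,\N(W)^2 .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:regular} with $t=W(x)$,
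\[
 F(W(x),W_x)=\int a(W(x),z)\bigl(W(x+z)-W(x)\bigr)\dd\mu(z)+O\bigl(|W_x-W(x)|_*^2\bigr),
\]
where $t\mapsto a(t,\cdot)\in L^2(\mu)$ is $C^2$. The function $\beta(z):=\sup_t|\partial_ta(t,z)|$ lies in $L^2(\mu)$, since it is bounded by $|\partial_ta(0,z)|+\int_I|\partial_t^2a(t,z)|\dd t$. Let $A(\cdot,z)$ be a primitive of $a(\cdot,z)$. The integrand differs from $A(W(x+z),z)-A(W(x),z)$ by at most $\beta(z)|W(x+z)-W(x)|^2$, and this difference of primitives has zero integral over $x\in\Omega$. The claim follows from \eqref{eq:N}, because $\jb z^2\in L^2(\mu)$.
\end{proof}

We use the Weyl quantization $\Op$ and the classes $S(\mathsf m)$ of symbols with $|\partial^\alpha a|\leq C_\alpha\mathsf m$ for all $\alpha$, where $\mathsf m=\jb x^N\jb p^j$. Three standard facts are needed \cite[Chapter 4]{Zw}. Composition of operators is a continuous map $S(\mathsf m_1)\times S(\mathsf m_2)\to S(\mathsf m_1\mathsf m_2)$. The action on Schwartz functions is a continuous map $S(\mathsf m)\times\mathcal S\to\mathcal S$. The norm of $\Op(a)$ on $L^2$ is bounded by a seminorm of $a$ in $S(1)$.

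A family $A[W]=\Op(a[W])$ is a \emph{regular operator of order $j$} if $a$ is a regular map into $S(\jb x^N\jb p^j)$ for some $N$ and is covariant, that is,
\[
 a[W_y](x,p)=a[W](x+y,p).
\]
Order $-\infty$ means order $j$ for every $j$. Sums, products and adjoints of regular operators are regular. Covariance implies that $a[W]$ is bounded in $S(\jb p^j)$, that $a[t]$ depends only on $p$, and that
\[
 a_t'(e^{iq\cdot x})=b(t,p,q)\,e^{iq\cdot x}.
\]
We call $b$ the \emph{response} of $A$. It determines $a_t'$, since trigonometric polynomials are dense in $L^2(\mu)$. With $p_\pm:=p\pm q/2$, the response of $A_1A_2$ is
\begin{equation}\label{eq:product}
 b_1(t,p,q)\,a_2[t](p_-)+a_1[t](p_+)\,b_2(t,p,q).
\end{equation}

All our operators are built from two examples. Let $\phi\in\mathcal S$ be real and even, with $\widehat\phi(0)=\int\phi=1$, and put $w:=\phi*W$. Then
\[
 |\partial^\alpha w|\leq C_\alpha\varepsilon_0,\qquad
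 |\partial^\alpha(w-t)(x)|\leq C_\alpha\jb x^{(d+5)/2}|W-t|_* .
\]
\begin{itemize}
\item[(a)] Let $f(t,p)$ be smooth for $t$ near $0$, with all derivatives $O(\jb p^j)$. By Taylor's formula, $\Op(f(w(x),p))$ is regular of order $j$ when $\varepsilon_0$ is small. Its response is $\widehat\phi(q)\,\partial_tf(t,p)$.
\item[(b)] Let $b(t,p,q)$ be real, smooth with bounded derivatives, even and compactly supported in $q$, and zero at $q=0$. Let $b^\sharp$ be the operator with the real symbol $\bigl(b(t',p,D)W\bigr)(x)\big|_{t'=w(x)}$. In this formula $W$ may be replaced by $W-t$ for any constant $t$. Hence $b^\sharp$ is regular of order $0$, vanishes on constants, and has response $b$.
\end{itemize}

\begin{lemma}\label{lem:remainder}
Let $A$ be a regular operator of order $0$ that vanishes on constants and has zero response. Then
\[
 |\jb{f,A[W]f}|\leq C\int m(x)|f(x)|^2\dd x,\qquad m(x):=\min_{t\in I}|W_x-t|_*^2 .
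\]
\end{lemma}

\begin{proof}
Peetre's inequality gives $m(x)\leq C\jb{x-y}^{d+5}m(y)$. Let $\psi_\alpha=\psi(\cdot-\alpha)$, $\alpha\in\Z^d$, be a partition of unity with $\psi\in C_c^\infty$. By \eqref{eq:regular}, the symbol of $\jb x^kA\psi$ is $O(m(0))$ in $S(1)$ for every $k$. By covariance,
\[
 \|\psi_\beta A\psi_\alpha\|\leq C_k\jb{\alpha-\beta}^{-k}m(\alpha)
 \leq C\jb{\alpha-\beta}^{-d-1}\sqrt{m(\alpha)m(\beta)}
\]
for large $k$. Now sum over $\alpha$ and $\beta$.
\end{proof}

A sharp spectral projection does not have a smooth symbol. The next lemma, on which the whole argument rests, shows that for first-order operators its diagonal values are nevertheless regular.

\begin{lemma}\label{lem:projection}
Let $e$ be a unit vector, and let $M$ be a self-adjoint regular operator of order $0$ whose symbol does not depend on $p\cdot e$. Put $\Pi:=\one(e\cdot D-M<0)$. If $A$ and $B$ are regular operators of order $-\infty$, then
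\[
 (A^*\Pi B)(x,x)=F[W_x]
\]
for a regular scalar map $F$.
\end{lemma}

\begin{proof}
Write $x=se+y$ with $y\perp e$. Then $M$ acts as a bounded, norm-continuous family of self-adjoint operators $M(s)$ on $L^2(e^\perp)$. Let $U(s,s')$ be the unitary solution of
\[
 \partial_sU(s,s')=iM(s)U(s,s'),\qquad U(s',s')=1 .
\]
Multiplication by $U(s,0)$ conjugates $e\cdot D$ to $e\cdot D-M$. The projection $\Pi^0:=\one(e\cdot D<0)$ has the kernel $\frac12\delta(s-s')+\operatorname{p.v.}(2\pi i(s-s'))^{-1}$. Thus, for $f,g\in\mathcal S$,
\begin{equation}\label{eq:kernel}
 \jb{f,\Pi g}=\jb{f,\Pi^0g}+\frac1{2\pi i}\iint\frac{\jb{f(s),(U(s,s')-1)g(s')}}{s-s'}\dd s\dd s'.
\end{equation}
Fix $t\in I$ and put $u=W-t$, $U_t(\sigma)=e^{i\sigma M[t]}$ and $Y(r)=M[W](r)-M[t]$. Two applications of Duhamel's formula give
\begin{align}
 U(s,s')={}&U_t(s-s')+i\int_{s'}^sU_t(s-r)Y(r)U_t(r-s')\dd r\notag\\
 &-\int_{s'}^s\int_{s'}^rU_t(s-r)Y(r)U(r,r')Y(r')U_t(r'-s')\dd r'\dd r .\label{eq:duhamel}
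\end{align}
The Fourier multiplier $U_t(\sigma)$ and its $t$-derivatives act on $\mathcal S(e^\perp)$ with bounds polynomial in $\sigma$. By regularity of $M$ there is therefore an $N$ such that, for every $k$,
\[
 \|Y(r)U_t(r-s)f(s)\|_{L^2(e^\perp)}\leq C_k(f)\,\jb r^N\jb s^{-k}\,|u|_* ,
\]
where $C_k(f)$ is a Schwartz seminorm. The same bound holds with $|u|_*^2$ once the linear part $M_t'u$ is subtracted from $Y$.

Insert \eqref{eq:duhamel} into \eqref{eq:kernel}. We have $|r|,|r'|\leq|s|+|s'|$, and the $r$-integration cancels the factor $(s-s')^{-1}$. In the last term the full propagator stands between two factors $Y$ and has norm one, so this term contributes $O(|u|_*^2)$. The second term is linear in $u$ up to $O(|u|_*^2)$. Hence $W\mapsto\Pi$ is a regular map into the sesquilinear forms that are bounded in a fixed Schwartz norm.

Finally, $A\delta_0$ and $B\delta_0$ are regular maps into $\mathcal S$, where $\delta_0$ is the Dirac mass. So $F:=\jb{A\delta_0,\Pi B\delta_0}$ is regular, and covariance gives the formula at every $x$.
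\end{proof}

We record the linear term. Let $P(p)$ be the symbol of $e\cdot D-M[t]$, and let $b$ be the response of $M$. Substitute $r=s-\lambda(s-s')$ in \eqref{eq:duhamel} and integrate over $s-s'$. This shows that the derivative of $\Pi$ at $t$ in the direction $e^{iq\cdot x}$ maps $e^{ip\cdot x}$ to
\begin{equation}\label{eq:linear}
 b(t,p+q/2,q)\int_0^1\delta\bigl((1-\lambda)P(p)+\lambda P(p+q)\bigr)\dd\lambda\ \ e^{i(p+q)\cdot x},
\end{equation}
in the sense of distributions in $p$.

\section{Projection averaging and the local upper bound}\label{sec:upper}

Let $e$ range over the $2d$ vectors $\pm e_1,\ldots,\pm e_d$, and let $p_\perp$ be the component of $p$ orthogonal to $e$. With $c_0=1/(2\sqrt d)$, the open sets
\[
 \{|p|<1\},\qquad\{|p|>1\},\qquad\{c_0<p\cdot e,\ |p_\perp|^2<1-c_0^2,\ |p|<2\}
\]
cover $\R^d$. Choose smooth functions $\chi_0,\chi_\infty,\chi_e\geq0$, supported in these sets, with $\sum_\nu\chi_\nu^2=1$. Let $\mathsf r:\R\to[0,\infty)$ be smooth and nondecreasing, constant on $(-\infty,0]$, and equal to the square root on $[c_0^2/2,\infty)$. Set
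\[
 k_e(t,p):=\mathsf r(1+t-|p_\perp|^2),\qquad P_e(t,p):=p\cdot e-k_e(t,p).
\]
For small $|t|$, the function $p^2-1-t$ is bounded away from zero on $\supp\chi_0$ and on $\supp\chi_\infty$, and
\begin{equation}\label{eq:factor}
 p^2-1-t=(p\cdot e+k_e)\,P_e,\qquad p\cdot e+k_e\geq c_0\qquad\text{on }\supp\chi_e .
\end{equation}

Since $\chi_{e_1}(e_1)=1$, we may fix a small $\eta>0$ with $\chi_{e_1}>0$ on $\{|p-e_1|\leq4\eta\}$. Let $0\leq\Theta\leq1$ be smooth and radial, with
\[
 \{\Theta=1\}=\{|p|\leq1+\eta\},\qquad\{\Theta>0\}=\{|p|<2\}.
\]
We also write $\Theta$ for $\Theta(D)$. In this section $w=\phi*W$, where $0\leq\widehat\phi\in C_c^\infty$ equals $1$ on $\{|q|\leq5\}$, and $\varepsilon_0$ is small in terms of these choices. Define
\begin{gather*}
 \Pi_e:=\one\bigl(\Op(P_e(w(x),p))<0\bigr),\\
 \gamma_0:=\chi_0(D)^2+\sum_e\chi_e(D)\,\Pi_e\,\chi_e(D).
\end{gather*}
Then $0\leq\gamma_0\leq1$. For $W=t$, \eqref{eq:factor} shows that $\gamma_0=\one(D^2<1+t)$.

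The density of $\gamma_0$ has no high frequencies. We supply them by a contraction. Put $g=\sqrt{1+W}$, $\bar g=\sqrt{1+w}$, and
\[
 J_0:=g\,\Theta\,\bar g^{-1},\qquad J:=\tfrac12J_0(3-J_0^*J_0).
\]
We have $\|J_0\|\leq2$ and $|\sigma(3-\sigma^2)|\leq2$ on $[0,2]$, so $\|J\|\leq1$. The choice of $\phi$ gives $\Theta g^2\Theta=\Theta\bar g^2\Theta$. Hence $J=gG$, where
\[
 G:=\tfrac12\Theta\bar g^{-1}\bigl(3-\bar g^{-1}\Theta\bar g^2\Theta\bar g^{-1}\bigr)
\]
is regular of order $-\infty$. The operator $\Gamma:=G\gamma_0G^*$ has a smooth kernel, depends on $W$ only through $w$, and satisfies
\begin{equation}\label{eq:pauli}
 0\leq g\Gamma g=J\gamma_0J^*\leq1 .
\end{equation}
By Lemma \ref{lem:projection} there are regular maps $n$ and $\tau$ such that
\[
 \Gamma(x,x)=n[W_x],\qquad\nabla_x\cdot\nabla_{x'}\Gamma(x,x')\big|_{x'=x}=\tau[W_x].
\]
For $W=t$ the operator $J=\frac12\Theta(3-\Theta^2)$ is the identity on the range of $\gamma_0$. Therefore
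\begin{equation}\label{eq:constants}
 (1+t)\,n[t]=\rho_0(1+t)^{d/2},\qquad\frac{\tau[t]}{n[t]}=\frac d{d+2}(1+t).
\end{equation}
In particular $n\geq\rho_0/2$ on $\B$ if $\varepsilon_0$ is small.

\begin{lemma}\label{lem:match}
There is $\varepsilon_1>0$ with the following property. If $\varrho$ is continuous and periodic and $|\varrho-\rho_0|\leq\varepsilon_1$, then there is $W\in\B$ with the same period cell such that
\[
 (1+W(x))\,n[W_x]=\varrho(x)\quad\text{for all }x,\qquad\N(W)\leq C\,\N(\varrho).
\]
\end{lemma}

\begin{proof}
\emph{Linearization.} The derivative at $W=0$ of the density $(1+W(x))n[W_x]$ of $J\gamma_0J^*$ is the Fourier multiplier
\[
 \ell(D)u(x)=\rho_0u(x)+n_0'(u_x).
\]
Here $\ell-\rho_0$ is the Fourier transform of an $L^1$ function. We claim that $\ell>0$ everywhere. Write $\ell=\ell_1+\ell_2$ for the contributions of $J$ and of $\gamma_0$.

Let $|p|<1$ and $\theta=\Theta(p+q)$. The derivatives of $J_0$ and $J_0^*J_0$ in the direction $e^{iq\cdot x}$ map $e^{ip\cdot x}$ to $e^{i(p+q)\cdot x}$ times $\frac12(1-\theta)$ and $-\frac12(1-\theta)^2$, respectively. It follows that
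\[
 \ell_1(q)=(2\pi)^{-d}\int_{|p|<1}\Bigl((1-\theta)+\tfrac12\theta(1-\theta)^2\Bigr)\dd p .
\]
This is nonnegative, and it is positive for $|q|>\eta$. Next put $\widetilde\chi_e=\frac12\Theta(3-\Theta^2)\chi_e$. By \eqref{eq:linear},
\begin{multline*}
 \ell_2(q)=\frac{\widehat\phi(q)}{(2\pi)^d}\sum_e\int_0^1\!\!\int\widetilde\chi_e(p)\,\widetilde\chi_e(p+q)\,\partial_tk_e(0,p+q/2)\\
 \times\delta\bigl((1-\lambda)P_e(0,p)+\lambda P_e(0,p+q)\bigr)\dd p\dd\lambda .
\end{multline*}
Every factor is nonnegative. Let $|q|\leq\eta$, $e=e_1$ and $|p_\perp|\leq\eta$. The delta function then fixes $p\cdot e$ within $2\eta$ of $1$, where all other factors are positive. Thus $\ell_2(q)>0$ for $|q|\leq\eta$, and the claim follows. By Wiener's lemma, $\ell(D)^{-1}$ is convolution with a finite measure.

\emph{Existence.} With $L=\ell(D)/\rho_0$, the equation to be solved is
\[
 W=L^{-1}\Bigl(\frac{\varrho}{n[W_\cdot]}-1+(L-1)W\Bigr).
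\]
Since $n[W_\cdot]=\rho_0(1+(L-1)W)+O(\|W\|_\infty^2)$, the right side has supremum norm at most $C(\varepsilon_1+\|W\|_\infty^2)$. For small $\varepsilon_1$ it therefore maps the ball of radius $2C\varepsilon_1$ in the continuous periodic functions into itself. It is continuous by \eqref{eq:kernel} and the bound $\|U(s,s')-\widetilde U(s,s')\|\leq|s-s'|\,\|M-\widetilde M\|$. It is compact, because it depends only on $w$ and hence on finitely many Fourier coefficients of $W$. Schauder's theorem gives a solution with $\|W\|_\infty\leq2C\varepsilon_1$.

\emph{The estimate.} Expand $n[W_x]$ at $t=W(x)$, and use \eqref{eq:constants} and $n_t'=n_0'+O(\varepsilon_1)$. This gives
\[
 \varrho(x)=\rho_0(1+W(x))^{d/2}+n_0'\bigl(W_x-W(x)\bigr)+O\bigl(\varepsilon_1|W_x-W(x)|_*\bigr).
\]
The middle term equals $(\ell(D)-\ell(0))W(x)$, and $\ell(0)=\rho_0d/2$. Thus
\[
 \ell(D)W=\varrho-f(W)+O\bigl(\varepsilon_1|W_x-W(x)|_*\bigr),\qquad
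 f(t):=\rho_0\bigl((1+t)^{d/2}-\tfrac d2t\bigr),
\]
where $|f'|\leq C\varepsilon_1$ on the range of $W$. The seminorm $\N$ is translation invariant, so $\ell(D)^{-1}$ is bounded for it. By \eqref{eq:N} we obtain $\N(W)\leq C\N(\varrho)+C\varepsilon_1\N(W)$, and the last term is absorbed when $\varepsilon_1$ is small.
\end{proof}

We now fix the local setting, which is also used in the next section. Take $\varepsilon_1<\rho_0/2$ small, and let $\zeta$ be a real smooth function supported in $\{|s-\rho_0|<\varepsilon_1/2\}$. For $0\leq\rho\in C_c^\infty(\R^d)$ put
\[
 \xi:=\zeta(\rho),\qquad\G(\rho):=\int_{\{|\rho-\rho_0|<\varepsilon_1\}}|\nabla\sqrt\rho|^2\dd x .
\]
Let $\vartheta$ be a smooth nondecreasing function with values in $[\rho_0-\varepsilon_1,\rho_0+\varepsilon_1]$ that is the identity for $|s-\rho_0|\leq\varepsilon_1/2$ and has zero derivative for $|s-\rho_0|\geq\varepsilon_1$. Choose an open cube $\Omega\supset\supp\rho$, and let $\varrho$ be the periodic extension of $\vartheta(\rho)|_\Omega$. Then $\varrho$ is smooth, and
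\begin{equation}\label{eq:truncate}
 \zeta(\varrho)=\xi\ \text{ on }\Omega,\qquad\varrho=\rho\ \text{ on }\supp\xi,\qquad\N(\varrho)^2\leq C\,\G(\rho).
\end{equation}

\begin{proposition}\label{prop:upper}
There is an operator $0\leq\gamma\leq\xi^2$ with density $\xi^2\rho$ such that
\[
 \Tr(-\Delta\gamma)\leq K_d\int\xi^2\rho^{1+2/d}\dd x+C\,\G(\rho).
\]
\end{proposition}

\begin{proof}
Take $W$ from Lemma \ref{lem:match} and put $\gamma=\xi g\Gamma g\xi$. By \eqref{eq:pauli}, $0\leq\gamma\leq\xi^2$, and the density of $\gamma$ is $\xi^2\rho$.

Abbreviate $n=n[W_x]$ and $\tau=\tau[W_x]$. Then $\gamma=v\widehat\Gamma v$, where $v=\xi\sqrt\rho$ and $\widehat\Gamma=n^{-1/2}\Gamma n^{-1/2}$ has diagonal $1$. Let $\widehat\tau$ be the kinetic energy density of $\widehat\Gamma$. For real $f$, that of $f\widehat\Gamma f$ is $|\nabla f|^2+f^2\widehat\tau$. The choice $f=\sqrt n$ shows that $\widehat\tau\leq\tau/n$, and the choice $f=v$ then gives
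\[
 \Tr(-\Delta\gamma)\leq\int|\nabla v|^2\dd x+\int_\Omega\zeta(\varrho)^2\varrho\,\frac\tau n\dd x .
\]
The first term is at most $C\G(\rho)$. Since $\varrho=(1+W)n$, the expression
\[
 \zeta(\varrho)^2\Bigl(\varrho\,\frac\tau n-K_d\,\varrho^{1+2/d}\Bigr)
\]
has the form $F(W(x),W_x)$ of Lemma \ref{lem:integrate}, and it vanishes on constants by \eqref{eq:constants}. Its integral is therefore at most $C\N(W)^2\leq C\G(\rho)$.
\end{proof}

\section{Factorization and the local lower bound}\label{sec:lower}

We keep $\chi_\nu$, $k_e$ and $P_e$, but use a different $\phi$.

\begin{lemma}\label{lem:factor}
For a suitable $\phi$ and small $\varepsilon_0$ there are operators $Z[W]\geq0$ such that
\begin{equation}\label{eq:certificate}
 -\Delta\geq1+w-Cm-Z[W]\qquad(W\in\B),
\end{equation}
with $w=\phi*W$ and $m$ as in Lemma \ref{lem:remainder}. The kernel of $Z[W]$ is smooth, and $Z[W](x,x)=z[W_x]$, where $z$ is regular and $z[t]=\frac2{d+2}\rho_0(1+t)^{1+d/2}$.
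\end{lemma}

\begin{proof}
Let $h(p)\leq p^2$ be smooth, equal to $p^2$ for $|p|\leq2$, at least $4$ for $|p|\geq2$, and constant for large $|p|$. Put $P_0=-1$ and $P_\infty=1$, and let $\nu$ range over $0$, $\infty$ and the directions $e$. By \eqref{eq:factor}, the functions
\[
 a_\nu(t,p):=\chi_\nu(p)\sqrt{(h(p)-1-t)/P_\nu(t,p)}
\]
are smooth with bounded derivatives for small $|t|$. They satisfy $a_\nu\geq c\chi_\nu$ and
\begin{equation}\label{eq:symbolfactor}
 \sum_\nu a_\nu^2P_\nu=h-1-t .
\end{equation}
By uniform continuity there are $\eta',c'>0$ such that
\[
 \sigma(t,p,q):=\sum_\nu a_\nu(t,p_+)\,a_\nu(t,p_-)\geq c'\qquad\text{for }|q|\leq\eta'.
\]
Choose $\phi$ with $\supp\widehat\phi\subset\{|q|<\eta'\}$. Let $A_\nu$ and $\mathsf P_\nu$ be the quantizations of $a_\nu(w(x),p)$ and $P_\nu(w(x),p)$, and put
\[
 R:=h(D)-1-w-\sum_\nu A_\nu\mathsf P_\nu A_\nu .
\]
This is a regular operator of order $0$ that vanishes on constants. By \eqref{eq:product} its response is
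\begin{multline*}
 r=-\widehat\phi(q)\Bigl(1+\sum_\nu\partial_ta_\nu(p)\bigl[(a_\nu P_\nu)(p_+)+(a_\nu P_\nu)(p_-)\bigr]\\
 +\sum_\nu a_\nu(p_+)a_\nu(p_-)\,\partial_tP_\nu(p)\Bigr).
\end{multline*}
Differentiating \eqref{eq:symbolfactor} in $t$ shows that $r=0$ at $q=0$. Hence $\widetilde r:=r/\sigma$, extended by zero for $|q|\geq\eta'$, satisfies the hypotheses of example (b).

We remove this response by a division. We claim that
\begin{equation}\label{eq:division}
 \widetilde r=\kappa_\nu+s_\nu\,\bigl(P_\nu(p_+)+P_\nu(p_-)\bigr),
\end{equation}
where $\kappa_\nu$ and $s_\nu$ are as in example (b), $\kappa_0=\kappa_\infty=0$, and $\kappa_e$ does not depend on $p\cdot e$. For $\nu=0,\infty$ take $s_\nu=\widetilde r/(2P_\nu)$. For $\nu=e$ put $\Lambda=\frac12(P_e(p_+)+P_e(p_-))$. Then $\Lambda$ is even in $q$, and $p-\Lambda e$ does not depend on $p\cdot e$. So we may take
\[
 \kappa_e=\widetilde r(t,p-\Lambda e,q),\qquad
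 s_e=\frac12\int_0^1(e\cdot\nabla_p\widetilde r\,)(t,p-\lambda\Lambda e,q)\dd\lambda .
\]

Now set $B_\nu=(1+s_\nu^\sharp)A_\nu$ and $\widetilde{\mathsf P}_\nu=\mathsf P_\nu+\kappa_\nu^\sharp$. The operator $\sum_\nu(B_\nu^*\widetilde{\mathsf P}_\nu B_\nu-A_\nu\mathsf P_\nu A_\nu)$ has order $0$ and vanishes on constants. By \eqref{eq:product} and \eqref{eq:division} its response is $\sigma\widetilde r=r$. Lemma \ref{lem:remainder}, applied to its difference with $R$, gives
\[
 h(D)-1-w\geq\sum_\nu B_\nu^*\widetilde{\mathsf P}_\nu B_\nu-Cm .
\]
This implies \eqref{eq:certificate} with
\[
 Z:=B_0^*B_0-\sum_eB_e^*\,\one(\widetilde{\mathsf P}_e<0)\,\widetilde{\mathsf P}_eB_e\geq0 .
\]
The operators $B_0$, $B_e$ and $\widetilde{\mathsf P}_eB_e$ have order $-\infty$, and $\widetilde{\mathsf P}_e$ is of the form required in Lemma \ref{lem:projection}. Thus $z$ is regular. Finally, $Z[t]=(D^2-1-t)_-$, which gives the value of $z[t]$.
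\end{proof}

\begin{proposition}\label{prop:lower}
Let $0\leq\gamma\leq1$ have finite rank and range in $C_c^\infty(\R^d)$, and let $\rho=\rho_\gamma$. Then
\[
 \Tr(-\Delta\,\xi\gamma\xi)\geq K_d\int\xi^2\rho^{1+2/d}\dd x-C\,\G(\rho).
\]
\end{proposition}

\begin{proof}
Define $W$ by $\varrho=\rho_0(1+W)^{d/2}$. For small $\varepsilon_1$ we have $W\in\B$, and $\N(W)^2\leq C\G(\rho)$ by \eqref{eq:truncate}. Since $\gamma\leq1$ and $Z\geq0$, we have $\Tr(Z\xi\gamma\xi)\leq\Tr(\xi Z\xi)$. Hence \eqref{eq:certificate} gives
\[
 \Tr(-\Delta\,\xi\gamma\xi)\geq\int_\Omega\zeta(\varrho)^2\bigl((1+w)\varrho-z[W_x]\bigr)\dd x-C\int_\Omega m\dd x .
\]
The last integral is at most $\N(W)^2$. The expression
\[
 \zeta(\varrho)^2\bigl((1+w)\varrho-z[W_x]-K_d\,\varrho^{1+2/d}\bigr)
\]
has the form $F(W(x),W_x)$ and vanishes on constants, because $1-\frac2{d+2}=\frac d{d+2}$. Lemma \ref{lem:integrate} completes the proof.
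\end{proof}

\section{Proofs of Theorem \ref{thm:main} and Corollary \ref{cor:TFW}}\label{sec:glue}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $\beta>1$ close to $1$, we can choose $\zeta$ so that
\[
 \sum_{j\in\Z}\zeta(\beta^{-jd}s)^2=1\qquad\text{for all }s>0 .
\]
Let $0\leq\rho\in C_c^\infty$ and put $\xi_j=\zeta(\beta^{-jd}\rho)$. The substitution $\rho\mapsto\beta^{-jd}\rho(\beta^{-j}\,\cdot)$ is implemented by a unitary dilation, and all terms of the theorem scale in the same way. So Propositions \ref{prop:upper} and \ref{prop:lower} hold with the same constant when $\xi$ is replaced by $\xi_j$ and $\G(\rho)$ by
\[
 \G_j:=\int_{\{|\beta^{-jd}\rho-\rho_0|<\varepsilon_1\}}|\nabla\sqrt\rho|^2\dd x .
\]
These sets have bounded overlap. Therefore
\begin{equation}\label{eq:overlap}
 \sum_j\G_j+\sum_j\int\rho\,|\nabla\xi_j|^2\dd x\leq C\int|\nabla\sqrt\rho|^2\dd x .
\end{equation}

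For the upper bound, let $\gamma_j$ be the operators from Proposition \ref{prop:upper} and put $\gamma=\sum_j\gamma_j$. Then $0\leq\gamma\leq\sum_j\xi_j^2\leq1$ and $\rho_\gamma=\rho$, so \eqref{eq:overlap} gives \eqref{eq:upper}.

For general $\rho$, approximate $\sqrt\rho$ in $H^1$ by functions $0\leq f_k\in C_c^\infty$, and let $\gamma^{(k)}$ be the operator just constructed for $f_k^2$. The right side of \eqref{eq:upper} converges by Sobolev's inequality. A subsequence of $\jb D\gamma^{(k)}\jb D$ converges weak-$*$ in the trace class to $\jb D\gamma\jb D$ for some $0\leq\gamma\leq1$. Since $\jb D^{-1}v\jb D^{-1}$ is compact for $v\in C_c(\R^d)$, we have $\rho_\gamma=\rho$. Lower semicontinuity of the kinetic energy proves \eqref{eq:upper}.

For the lower bound, let first $\gamma$ be as in Proposition \ref{prop:lower}. The IMS formula reads
\[
 \Tr(-\Delta\gamma)=\sum_j\Tr(-\Delta\,\xi_j\gamma\xi_j)-\sum_j\int\rho_\gamma|\nabla\xi_j|^2\dd x .
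\]
With Proposition \ref{prop:lower} and \eqref{eq:overlap}, it bounds $\Tr(-\Delta\gamma)$ from below by the right side of \eqref{eq:lower}.

A general $\gamma$ of finite energy in \eqref{eq:T} equals $\sum_i|v_i\rangle\langle v_i|$ with $v=(v_i)\in H^1(\R^d;\ell^2)$. Truncating the sum, mollifying and cutting off all preserve $0\leq\gamma\leq1$, and they approximate $v$ in $H^1$. The map $v\mapsto|v|=\sqrt{\rho_\gamma}$ is continuous in $H^1$, so the bound passes to the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:TFW}]
Lieb's variational principle \cite{Lieb81} states that $E_N$ is at most the Hartree--Fock energy of any operator $0\leq\gamma\leq1$ on $L^2(\R^3;\mathbb C^2)$ with trace $N$. The exchange term is nonpositive and may be dropped. Take $\gamma=\gamma'\otimes1_{\mathbb C^2}$ with $\rho_{\gamma'}=\rho/2$, and apply \eqref{eq:upper} to $\rho/2$.
\end{proof}

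\section{Proof of Theorem \ref{thm:constant}}\label{sec:constant}

We combine two known inequalities by means of a commutator sum rule of the type used by Harrell and Stubbe \cite{HS}. The first inequality is \cite[Proposition 4]{RS}. If $u_1,\ldots,u_N$ are orthonormal $H^1$ functions on $\R$ with values in a Hilbert space, and $Q_{jk}(s)=\jb{u_j(s),u_k(s)}$, then
\begin{equation}\label{eq:RS}
 \sum_j\int\|u_j'\|^2\dd s\geq\frac{\pi^2}4\int\tr Q^3\dd s .
\end{equation}
The second is the semiclassical bound for squares of eigenvalues \cite{LW}. In dimension $d-2$ it reads
\begin{equation}\label{eq:LW}
 \Tr(-\Delta-V)_-^2\leq8\pi L_{1,d}^{\rm cl}\int_{\R^{d-2}}V_+^{1+d/2},
\end{equation}
and for $d=2$ this is an identity between numbers.

\begin{proof}[Proof of Theorem \ref{thm:constant}]
\emph{Choice of the coupling.} It suffices to treat $0\leq V\in C_c^\infty$. Consider the continuous function $\alpha\mapsto\alpha^{d/2}\Tr(-\alpha\Delta-V)_-$. By Weyl's law it tends to $L_{1,d}^{\rm cl}\int V^{1+d/2}$ as $\alpha\to0$. It tends to $0$ as $\alpha\to\infty$, by the Lieb--Thirring inequality with exponent $1/2$ and because the lowest eigenvalue tends to $0$. If it never exceeds the Weyl limit, there is nothing to prove. Otherwise it has a maximum, which lies at $\alpha=1$ after $V$ is multiplied by a constant.

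Let $H=-\Delta-V$ and $\gamma=\one(H<0)$. Write $Hu_j=-a_ju_j$, where $u_1,\ldots,u_N$ is a real orthonormal basis of the range of $\gamma$. These are Schwartz functions. Put $\theta=\frac1d\Tr(-\Delta\gamma)$. We have $\int V\rho_\gamma-\alpha d\theta\leq\alpha^{-d/2}\Tr H_-$ for all $\alpha>0$, with equality at $\alpha=1$. Differentiation gives
\begin{equation}\label{eq:virial}
 \Tr H_-=2\theta .
\end{equation}

\emph{A sum rule.} Fix a unit vector $e$ and write $s=e\cdot x$, $\partial=e\cdot\nabla$ and $u=(u_j)$. Define
\[
 v_j:=\gamma\,\partial u_j-a_j(1-\gamma)\,su_j .
\]
From $(H+a_j)su_j=-2\partial u_j$ we obtain
\[
 v_j-\partial u_j=\frac{a_j-H}{a_j+H}(1-\gamma)\,\partial u_j .
\]
Since $H\geq0$ on the range of $1-\gamma$,
\begin{equation}\label{eq:close}
 \|v-\partial u\|\leq\|\partial u\| .
\end{equation}
The same equation gives $(a_j-a_k)\jb{u_k,su_j}=-2\jb{u_k,\partial u_j}$. For a real antisymmetric operator $A$ it follows that
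\begin{equation}\label{eq:sumrule}
 \jb{v,Au}=-\sum_ja_j\jb{su_j,Au_j}=\frac12\sum_ja_j\jb{u_j,[A,s]u_j}.
\end{equation}

We apply this to $A=\partial$, for which $[A,s]=1$, and to the operator with kernel $-\operatorname{p.v.}\gamma(x,x')/(s-s')$, for which $[A,s]=\gamma$. In the second case $Au=b$, where
\[
 b:=-B(s)u,\qquad B(s):=\operatorname{p.v.}\!\int\frac{Q(s')}{s-s'}\dd s',\qquad
 Q(s):=\int_{e\cdot x=s}uu^{\mathsf T}.
\]
By \eqref{eq:virial} and \eqref{eq:sumrule},
\begin{equation}\label{eq:products}
 \jb{v,\partial u}=\jb{v,b}=\theta .
\end{equation}

The matrix $B-i\pi Q$ is the boundary value of the Cauchy integral of $Q$ in the upper half-plane, so $\int\tr(B-i\pi Q)^3\dd s=0$. Taking the imaginary part and using \eqref{eq:RS}, we find
\begin{equation}\label{eq:norm}
 \|b\|^2=\int\tr(B^2Q)\dd s=\frac{\pi^2}3\int\tr Q^3\dd s\leq\frac43\|\partial u\|^2 .
\end{equation}
With $\widehat Q(q)=\int e^{-iq\,e\cdot x}uu^{\mathsf T}\dd x$, we also have
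\begin{equation}\label{eq:cross}
 \jb{\partial u,b}=\frac12\int\tr(QB')\dd s=\frac12\int_0^\infty q\,\|\widehat Q(q)\|_{\rm HS}^2\dd q .
\end{equation}

\emph{Averaging over directions.} Let $\mathbb E$ denote the uniform average over the coordinate $2$-planes $\Sigma$ and the unit vectors $e\in\Sigma$. Then $\mathbb E\|\partial u\|^2=\theta$. Define $\lambda$ by $\mathbb E\jb{\partial u,b}=\lambda\theta$. By \eqref{eq:close}, \eqref{eq:products} and \eqref{eq:norm},
\begin{gather*}
 \mathbb E\jb{\partial u-v,\,b-\lambda\partial u}=(\lambda-1)\theta,\\
 \mathbb E\|\partial u-v\|^2\leq\theta,\qquad
 \mathbb E\|b-\lambda\partial u\|^2\leq\bigl(\tfrac43-\lambda^2\bigr)\theta .
\end{gather*}
The Cauchy--Schwarz inequality yields $(\lambda-1)^2\leq\frac43-\lambda^2$, and hence $\lambda\leq\frac12(1+\sqrt{5/3})$.

For $y\in\Sigma$, let $\gamma_y\geq0$ be the operator whose kernel is the restriction of the kernel of $\gamma$ to $y+\Sigma^\perp$. Polar coordinates in $\Sigma$ and Plancherel's theorem turn \eqref{eq:cross} into
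\[
 \lambda\theta=\pi\,\mathbb E\int_\Sigma\Tr\gamma_y^2\dd y .
\]
In particular $\lambda>0$. Let $H_y$ be the operator $-\Delta-V$ on $y+\Sigma^\perp$. The mean kinetic energy along $\Sigma^\perp$ is $(d-2)\theta$, so
\[
 \Tr H_-=\mathbb E\int_\Sigma\Bigl(-\Tr(H_y\gamma_y)-\frac{2\pi}\lambda\Tr\gamma_y^2\Bigr)\dd y
 \leq\frac\lambda{8\pi}\,\mathbb E\int_\Sigma\Tr(H_y)_-^2\dd y .
\]
By \eqref{eq:LW}, the right side is at most $\lambda L_{1,d}^{\rm cl}\int V^{1+d/2}$.
\end{proof}

\end{document}
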